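\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\renewcommand\epsilon{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[Weyl's conjecture for almost every domain]{Weyl's conjecture with a power saving\\ for almost every domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Dirichlet and Neumann eigenvalues of almost every bounded $C^s$ domain in $\R^d$, where $s>1$ and $d\ge2$, obey Weyl's two-term law with a remainder that is smaller than the second term by a power. In high dimensions the unsmoothed counting function also exhibits the curvature terms of the Weyl expansion. Here ``almost every'' refers to an explicit, arbitrarily small random deformation of an arbitrary domain. The proof rests on a concentration inequality and on a polynomial structure of the wave trace.
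\end{abstract}

\maketitle

\section*{Introduction}

The subject of this paper is the remainder in Weyl's law for a typical bounded domain $\Omega\subset\R^d$, $d\ge2$. Let $H_\Omega\ge0$ be the Dirichlet or the Neumann Laplacian on $\Omega$, let $\lambda_j^2$ be its eigenvalues, and set
$$N_\Omega(\lambda):=\#\{j:\ \lambda_j\le\lambda\}.$$
With $c_d:=(4\pi)^{-d/2}/\Gamma(1+d/2)$, Weyl's conjecture \cite{Weyl} asserts that
\begin{equation}\label{eq:weyl}
N_\Omega(\lambda)=c_d|\Omega|\lambda^d\mp\tfrac14c_{d-1}|\partial\Omega|\lambda^{d-1}+o(\lambda^{d-1}),
\end{equation}
the upper sign corresponding to the Dirichlet condition.

Courant \cite{Courant} obtained the first term with remainder $O(\lambda^{d-1}\log\lambda)$, and Seeley \cite{Seeley} removed the logarithm for smooth domains. Ivrii \cite{Ivrii80} proved \eqref{eq:weyl} for smooth domains whose periodic billiard trajectories have measure zero, a condition which is Baire generic by work of Petkov and Stojanov \cite{PS}. These results give no rate in \eqref{eq:weyl}. To our knowledge, a remainder $O(\lambda^{d-1-\delta})$ with $\delta>0$ has been published only for special domains, such as boxes, discs and annuli, where the problem reduces to counting lattice points; see, for instance, \cite{KF,GMWW}. Much more is known for averages of $N_\Omega$ \cite{FG,FL}, and lower bounds on the remainder are given in \cite{EPT}.

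A power saving requires an understanding of spectral clusters of polynomially small width, and the same obstacle is met on closed manifolds. There, Frank and Sabin \cite{FS} found optimal bounds for clusters of unit width, which interpolate between Sogge's eigenfunction bounds and the sharp Weyl law. They asked what can be gained by passing to eigenspaces, and pointed to the improved Weyl remainder of the torus. For typical metrics a power saving has long been expected. Canzani and Galkowski \cite{CG} obtained a gain of a fractional power of $\log\lambda$ for a predominant set of metrics of large finite regularity. Logarithms arise because the classical dynamics describes the wave group, in general, only up to times of order $\log\lambda$.

We prove a power saving in the setting of Weyl's conjecture. Take any bounded domain of class $C^s$, $s>1$, and deform it by the map $x\mapsto e^{w(x)}x$, where $w$ is an explicit random function of arbitrarily small $C^s$ norm. We show (see Theorem \ref{thm:main}) that the resulting domain $\Omega$ almost surely satisfies
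\begin{equation}\label{eq:main}
N_\Omega(\lambda)=\sum_{0\le n<s}A_n(\Omega)\lambda^{d-n}+O(\lambda^{d-1-\delta})
\qquad\text{for all}\quad \delta<\delta(d,s):=\frac{(d-1)(s-1)}{2s^2+d-1}.
\end{equation}
The $A_n(\Omega)$ are multiples of the heat invariants, and the terms $n=0,1$ are those in \eqref{eq:weyl}. For instance, the remainder in \eqref{eq:weyl} for almost every $C^2$ domain is $O(\lambda^{8/9+\epsilon})$ in the plane and $O(\lambda^{9/5+\epsilon})$ in three dimensions.

Since $\delta(d,s)\to s-1$ as $d\to\infty$, formula \eqref{eq:main} goes beyond two terms. For $d\ge18$, almost every $C^4$ domain obeys a \emph{three-term} Weyl law, whose third term is given by the total mean curvature of the boundary. Any prescribed number of terms is reached for suitable $s$ and $d$. For $C^\infty$ domains we gain a factor $\lambda^{-\gamma(\lambda)}$, where $\gamma$ tends to zero as slowly as we wish (Theorem \ref{thm:smooth}).

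The proof uses no information on long billiard trajectories. We split the boundary into about $r^{1-d}$ patches of size $r$, which are displaced independently, and make two observations.

First, moving one patch changes the oscillating part of $N_\Omega(\lambda)$ by at most about $(\lambda r)^{d-1}$, even if the patch moves by many wavelengths. The oscillating part therefore stays within about $\lambda^{d-1}r^{(d-1)/2}$ of its expectation.

Second, this expectation is negligible. By finite speed of propagation, the wave trace at time $T$ is a sum of functions of $O(1+T/r)$ patches each. Bernstein's inequality for polynomials then shows that its expectation varies slowly when all patches are moved together. But this collective motion is a dilation, under which the wave trace oscillates quickly. The two facts are compatible only if the expectation is small.

Several of these ideas have antecedents. The first observation is related to the spectral shift bounds of \cite{HKNSV}, and concentration via rank inequalities is familiar for random matrices \cite{BCC}. Trading a shift of all random parameters for a shift of the energy goes back to Wegner \cite{Wegner}. Our use of the degree is modelled on the polynomial method for quantum algorithms \cite{BBCMW} and for random matrices \cite{CGTV}. For short times we use Ivrii's expansion for smooth domains, after regularizing the boundary at a scale depending on $\lambda$, in the spirit of \cite{Ivrii03}.

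Some questions remain open. We do not obtain a fixed power for $C^\infty$ domains, and we do not expect $\delta(d,s)$ to be optimal. The result concerns the counting function only, and it would be interesting to have pointwise bounds on the densities of the corresponding thin clusters. Finally, the method does not decide \eqref{eq:weyl} for any given domain.

Section \ref{sec:local} treats the effect of moving one patch. The main theorems are stated in Section \ref{sec:main} and reduced there to two propositions, which are proved in Sections \ref{sec:long} and \ref{sec:short}. The appendix derives a uniform version of Ivrii's expansion from the classical one.

\section{Local perturbations of a domain}\label{sec:local}

One of the two boundary conditions is fixed throughout, and $V(\Omega)$ denotes the corresponding form domain, $H^1_0(\Omega)$ or $H^1(\Omega)$. The letter $\Lambda$ stands for a sufficiently large parameter, and $L:=\log\Lambda$. A quantity is \emph{negligible} if it is $O(\Lambda^{-M})$ for every $M$.

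Fix a bounded Lipschitz domain $\Omega_0$ and an open ball $B\supset\overline{\Omega_0}$. We call a domain \emph{admissible} if it equals $\Phi(\Omega_0)$ for some $\Phi\in C^1(\overline B,\R^d)$ with $|D\Phi-I|\le1/2$. Such maps are uniformly bi-Lipschitz. Hence the following facts hold for all admissible $\Omega$, with constants depending only on $\Omega_0$.
\begin{enumerate}
\item[(a)] $N_\Omega(\tau)\le C(1+\tau)^d$ for $\tau\ge0$.
\item[(b)] For $0<\sigma\le R$, the part of $\partial\Omega$ in a cube of side $R$ can be covered by $C(R/\sigma)^{d-1}$ balls of radius $\sigma$.
\item[(c)] For $0<\sigma\le1$, $\Omega$ is, up to a null set, a union of boundedly overlapping open \emph{$\sigma$-cells} of diameter at most $\sigma$ and volume at least $c\sigma^d$. On each of them, $\|v\|_{L^2}\le C\sigma\|\nabla v\|_{L^2}$ for functions $v$ of mean zero.
\end{enumerate}
For (c), write $\Omega_0$ as a finite union of bi-Lipschitz images of cubes and subdivide the cubes.

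Fix a real, even Schwartz function $\chi$ such that $\widehat\chi(t)=\int e^{-it\tau}\chi(\tau)\,d\tau$ is supported in $(-1,1)$ and equals $1$ on $[-\frac12,\frac12]$. For $T>0$ let $\chi_T(\tau):=T\chi(T\tau)$ and
$$f_{\lambda,T}(\tau):=\int_{-\lambda}^\lambda\chi_T(\tau-\sigma)\,d\sigma,\qquad N^T_\Omega(\lambda):=\Tr f_{\lambda,T}(\sqrt{H_\Omega}).$$
The function $f_{\lambda,T}$ is even and its Fourier transform is supported in $(-T,T)$, so $N^T_\Omega$ involves the wave group only up to time $T$. If $N_\Omega$ is extended as an odd function, then $N^T_\Omega=N_\Omega*\chi_T$. Note that convolution with $\chi_T$ reproduces polynomials.

\begin{theorem}\label{thm:local}
Let $\epsilon>0$ and let $Q$ be an open cube of side $R\in[\Lambda^{-1},\Lambda]$. Let $\Omega,\Omega'$ be admissible domains which coincide outside a compact subset of $Q$. Then, for $\Lambda/2\le\lambda\le4\Lambda$ and $\Lambda^{-1+\epsilon}\le T\le\Lambda^{4d}$,
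$$\left|N^T_\Omega(\lambda)-N^T_{\Omega'}(\lambda)-c_d(|\Omega|-|\Omega'|)\lambda^d\right|\le L^C(\Lambda R)^{d-1}.$$
The constant $C$ and the lower threshold for $\Lambda$ depend only on $\Omega_0$, $\chi$ and $\epsilon$.
\end{theorem}

We deduce this from a bracketing lemma. Let $V^{\rm out}$ be the space of all $v\in V(\Omega)$ which vanish on $\Omega\cap Q$. Let $N^{\rm out}(\tau)$ be the maximal dimension of a subspace of $V^{\rm out}$ on which $\|\nabla v\|\le\tau\|v\|$. Unmarked norms are $L^2$ norms.

\begin{lemma}\label{lem:cut}
Let $\Omega$ be admissible, let $Q$ be an open cube of side $R\in[\Lambda^{-1},\Lambda]$, and put $\eta:=e^{-L^2}$. Then, for $0\le\tau\le8\Lambda$,
$$N^{\rm out}(\tau)-L^C(\Lambda R)^{d-1}\le N_\Omega(\tau)-c_d|\Omega\cap Q|\tau^d\le N^{\rm out}(\tau+\eta)+L^C(\Lambda R)^{d-1}.$$
\end{lemma}

Taking for $Q$ a cube of fixed size containing $\overline\Omega$, we recover a form of Courant's bound,
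\begin{equation}\label{eq:courant}
N_\Omega(\tau)=c_d|\Omega|\tau^d+O(L^C\Lambda^{d-1}),\qquad 0\le\tau\le8\Lambda.
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:cut}]
Put $h:=1/\Lambda$ and $S:=\partial(\Omega\cap Q)$. Consider the maximal closed dyadic cubes contained in $\Omega\cap Q$, and let $U$ be the union of the interiors of those of side at least $h$. The parent of each such cube meets $S$. By (b), there are therefore $O((R/\sigma)^{d-1})$ cubes of side $\sigma$, and there are $O(L)$ values of $\sigma$. The cubes cover $\Omega\cap Q$ except for a part of the $Ch$-neighborhood of $S$, which has volume $O(hR^{d-1})$.

The Dirichlet counting function of a cube of side $\sigma\ge h$ is $c_d\sigma^d\tau^d+O((\sigma\Lambda)^{d-1})$ for $\tau\le9\Lambda$. Thus the Dirichlet counting function of $U$ satisfies
\begin{equation}\label{eq:cubes}
N^{\rm D}_U(\tau)=c_d|\Omega\cap Q|\tau^d+O(L(\Lambda R)^{d-1}),\qquad0\le\tau\le9\Lambda.
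\end{equation}
Since $H^1_0(U)\oplus V^{\rm out}\subset V(\Omega)$, the lower bound follows from the min-max principle.

For the upper bound, let $Z:=\overline{\Omega\cap Q}\setminus U$. By the count above, $Z$ can be covered by $O(L(\Lambda R)^{d-1})$ balls of radius $h$. Put $Z_i:=\{x\in\Omega:\ \dist(x,Z)<ih\}$. Let $W$ be the span of the eigenfunctions with $\lambda_j\le\tau$. The operator $P:=H_\Omega/(8\Lambda)^2$ is a contraction on $W$. We will find a subspace of $W$ of small codimension whose elements are extremely small near $Z$.

For $v\in W$ and real Lipschitz functions $\zeta$ we have
\begin{equation}\label{eq:ims}
\|\nabla(\zeta v)\|^2=\operatorname{Re}\langle H_\Omega v,\zeta^2v\rangle+\|v\nabla\zeta\|^2,
\end{equation}
and consequently
\begin{equation}\label{eq:cacc}
h\|\nabla v\|_{L^2(Z_i)}\le C\left(\|v\|_{L^2(Z_{i+1})}+\|Pv\|_{L^2(Z_{i+1})}\right).
\end{equation}
Suppose that $v$ has mean zero on every $\epsilon_0h$-cell which meets $Z_i$. If the constant $\epsilon_0\in(0,1)$ is small enough, then (c) and \eqref{eq:cacc} give
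\begin{equation}\label{eq:step}
\|v\|_{L^2(Z_i)}\le C\epsilon_0h\|\nabla v\|_{L^2(Z_{i+1})}\le e^{-1}\max\left\{\|v\|_{L^2(Z_{i+2})},\|Pv\|_{L^2(Z_{i+2})}\right\}.
\end{equation}

Let $m:=\lceil2L^2\rceil$. Let $W_0$ consist of those $v\in W$ for which $v,Pv,\dots,P^mv$ have mean zero on every $\epsilon_0h$-cell meeting $Z_{2m+3}$. The codimension of $W_0$ in $W$ is $O(m^{d+1}L(\Lambda R)^{d-1})$. For $v\in W_0$ put
$$y_n:=\max_{0\le i\le n+1}\|P^iv\|_{L^2(Z_{2n+3})}.$$
By \eqref{eq:step} we have $y_n\le e^{-1}y_{n+1}$ for $n<m$, so $y_0\le e^{-m}\|v\|$. Using \eqref{eq:cacc} once more,
$$\|v\|_{L^2(Z_2)}+h\|\nabla v\|_{L^2(Z_2)}\le Ce^{-m}\|v\|.$$

Now let $\zeta:=\min\{1,(h^{-1}\dist(\cdot,Z)-1)_+\}$. The last bound shows that $v\mapsto\zeta v$ is injective on $W_0$ and that
$$\|\nabla(\zeta v)\|\le(\tau+C\Lambda e^{-m})\|\zeta v\|\le(\tau+\eta)\|\zeta v\|,\qquad v\in W_0.$$
Since $\zeta$ vanishes near $Z\supset\partial U$, we have $\zeta v\in H^1_0(U)\oplus V^{\rm out}$. Therefore $\dim W_0\le N^{\rm D}_U(\tau+\eta)+N^{\rm out}(\tau+\eta)$, and \eqref{eq:cubes} completes the proof.
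\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
The two domains coincide near $\R^d\setminus Q$, so they have the same function $N^{\rm out}$. By Lemma \ref{lem:cut}, for $0\le\tau\le8\Lambda$,
$$\left|N_\Omega(\tau)-N_{\Omega'}(\tau)-c_d(|\Omega|-|\Omega'|)\tau^d\right|\le2L^C(\Lambda R)^{d-1}+N^{\rm out}(\tau+\eta)-N^{\rm out}(\tau).$$
We convolve the function inside the absolute value with $\chi_T$ and evaluate at $\lambda$. By (a), the integral of $N^{\rm out}(\tau+\eta)-N^{\rm out}(\tau)$ over $[0,8\Lambda]$ is $O(\eta\Lambda^d)$, so this term contributes $O(T\eta\Lambda^d)$, which is negligible. The contribution of $\tau\notin[0,8\Lambda]$ is negligible by (a), because $\Lambda T\ge\Lambda^\epsilon$.
\end{proof}

\section{Weyl asymptotics for almost every domain}\label{sec:main}

\subsection{Statement of the results}

We first define the random deformation. Fix a non-negative $\psi\in C^\infty_0((-1,1)^d)$ with $\sum_{j\in\Z^d}\psi(\cdot-j)=1$. Let $\omega_{\ell,j}$, $\ell\ge1$, $j\in\Z^d$, be independent random variables with density
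$$p(z):=c\,e^{-1/(1-z^2)}\,\mathbf 1_{(-1,1)}(z).$$
Let $\Phi_0\in C^1(\overline B,\R^d)$ satisfy $|\Phi_0(x)-x|+|D\Phi_0(x)-I|\le1/4$; the basic example is the identity. Given amplitudes $a_\ell>0$, we set
\begin{equation}\label{eq:model}
w_\omega(x):=\sum_{\ell\ge1}a_\ell\sum_{j\in\Z^d}\omega_{\ell,j}\,\psi(2^\ell x-j),\qquad\Phi_\omega:=e^{w_\omega}\Phi_0,\qquad\Omega_\omega:=\Phi_\omega(\Omega_0).
\end{equation}
We always assume that $\sum_\ell2^\ell a_\ell$ is so small, in terms of $B$ and $\psi$, that $|D\Phi_\omega-I|\le1/2$ on $B$ whenever all $|\omega_{\ell,j}|\le2$. All these domains are then admissible.

Next we define the coefficients. For a bounded smooth domain $D$ and $\beta\in C^\infty(\overline D)$ one has $\Tr\beta e^{-tH_D}\sim\sum_{n\ge0}b_n(D,\beta)t^{(n-d)/2}$ as $t\to0$, with locally computable coefficients \cite{BG}. We put
$$A_n(D,\beta):=\frac{b_n(D,\beta)}{\Gamma(1+\frac{d-n}2)},\qquad A_n(D):=A_n(D,1).$$
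For $n\ge1$, $A_n(D)$ is the integral over $\partial D$ of a universal polynomial in the second fundamental form and its covariant derivatives. This polynomial has weight $n-1$ if the $i$-th derivative is given weight $i+1$. The same formula therefore defines $A_n(\Omega)$ for domains of class $C^n$. If $k_1,\dots,k_{d-1}$ are the principal curvatures, taken positive for a ball, then
$$A_0=c_d|\Omega|,\qquad A_1=\mp\tfrac14c_{d-1}|\partial\Omega|,\qquad A_2=\frac{1}{3(4\pi)^{d/2}\Gamma(d/2)}\int_{\partial\Omega}(k_1+\dots+k_{d-1}).$$

The following is our main result. For non-integer $s$, $C^s$ denotes the H\"older class.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and $s>1$, and let $\Omega_0$ and $\Phi_0$ be of class $C^s$. Let $a_\ell=\kappa\,\ell^{-2}2^{-s\ell}$ with $\kappa>0$ small. Then, almost surely, for both boundary conditions,
$$N_{\Omega_\omega}(\lambda)=\sum_{0\le n<s}A_n(\Omega_\omega)\lambda^{d-n}+O(\lambda^{d-1-\delta})\qquad\text{as }\lambda\to\infty$$
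for every $\delta<\delta(d,s)=\dfrac{(d-1)(s-1)}{2s^2+d-1}$. The implicit constant may depend on $\omega$.
\end{theorem}

\begin{theorem}\label{thm:smooth}
Let $d\ge2$, let $\Omega_0$ and $\Phi_0$ be smooth, and let $\gamma(\lambda)>0$ tend to zero as $\lambda\to\infty$. There are numbers $\alpha_\ell>0$, depending only on $\gamma$ and decaying faster than any power of $2^{-\ell}$, with the following property. For $a_\ell=\kappa\alpha_\ell$ with $\kappa>0$ small, the smooth domain $\Omega_\omega$ almost surely satisfies \eqref{eq:weyl} with remainder $O(\lambda^{d-1-\gamma(\lambda)})$.
\end{theorem}

\begin{remark}[The meaning of ``almost every'']
In Theorem \ref{thm:main} we have $\|w_\omega\|_{C^s}\le C\kappa$. Hence the domains satisfying \eqref{eq:main} are dense among all bounded $C^s$ domains. Moreover, every domain close to $\Omega_0$ has the form $\Phi_0(\Omega_0)$, and a single compactly supported law for $w_\omega$ works for all $\Phi_0$. This is the multiplicative form of prevalence, the infinite-dimensional notion of ``almost every'' from \cite{HSY}. By Fubini's theorem, $\Phi_0$ may itself be random with an arbitrary law, as long as it is independent of $\omega$.
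\end{remark}

\begin{remark}[The third term]
For $d\ge18$ we have $\delta(d,4)\ge51/49$. Thus, for almost every $C^4$ domain, the remainder in \eqref{eq:weyl} equals $(A_2+o(1))\lambda^{d-2}$. If the principal curvatures are positive, which is an open condition, then $A_2>0$ and we have found the exact order of this remainder. Such a law cannot hold for every domain, because the ball has eigenvalues whose multiplicity is of order $\lambda^{d-2}$; see also \cite{EPT}.
\end{remark}

Applying Theorem \ref{thm:main} with a slightly larger $\delta$ at both ends of an interval, we obtain the dimension of thin spectral clusters.

\begin{corollary}
In the setting of Theorem \ref{thm:main}, let $0<\delta<\delta(d,s)$. Almost surely,
$$N_{\Omega_\omega}(\lambda+\eta)-N_{\Omega_\omega}(\lambda)=(1+o(1))\,d\,c_d|\Omega_\omega|\,\eta\,\lambda^{d-1}$$
uniformly in $\lambda^{-\delta}\le\eta\le1$. In particular, $\lambda_{j+1}-\lambda_j=O(\lambda_j^{-\delta})$, and the multiplicity of $\lambda_j^2$ is $O(\lambda_j^{d-1-\delta})$.
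\end{corollary}

\subsection{Ingredients in the proof}

The first ingredient is the heart of the paper. It says that all times longer than a small negative power of $\Lambda$ together contribute little to the counting function. It needs only Lipschitz regularity of $\Omega_0$ and holds for general amplitudes.

\begin{proposition}[Long times]\label{prop:long}
Let $\epsilon>0$ and $r=2^{-\ell}$. Assume that $0<T\le r$ and $\Lambda Ta_\ell\ge\Lambda^\epsilon$. Then, with probability at least $1-e^{-L^2}$,
$$\sup_{\Lambda\le\lambda\le2\Lambda}\left|N_{\Omega_\omega}(\lambda)-N^T_{\Omega_\omega}(\lambda)\right|\le L^C\Lambda^{d-1}r^{(d-1)/2}.$$
The constant $C$ and the lower threshold for $\Lambda$ do not depend on $\ell$ and $T$.
\end{proposition}

The second ingredient is deterministic.

\begin{proposition}[Short times]\label{prop:short}
Let $\Omega$ be a bounded domain of class $C^s$, $s>1$, and let $\epsilon>0$. Then, uniformly for $\Lambda\le\lambda\le2\Lambda$ and $\Lambda^{-1+\epsilon}\le T\le\Lambda^{-\epsilon}$,
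$$N^T_\Omega(\lambda)=\sum_{0\le n<s}A_n(\Omega)\lambda^{d-n}+O(L^C\Lambda^dT^s).$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Propositions \ref{prop:long} and \ref{prop:short}]
Let $0<\delta<\delta(d,s)$. For $\Lambda$ a large power of two, let $T:=\Lambda^{-(1+\delta)/s}$, and choose $r=2^{-\ell}$ within a factor $2$ of $\Lambda^{-2\delta/(d-1)}$. Then
$$\Lambda Ta_\ell\ge c\kappa L^{-2}\Lambda^\nu,\qquad\nu:=1-\frac{1+\delta}s-\frac{2s\delta}{d-1},$$
and $\nu>0$ is equivalent to $\delta<\delta(d,s)$. It also implies $2\delta/(d-1)<1/s$, so $T\le r$. By the Borel--Cantelli lemma, the bound of Proposition \ref{prop:long} almost surely holds for all large $\Lambda$ of this form. We add the bound of Proposition \ref{prop:short} for the $C^s$ domain $\Omega_\omega$. Both errors are $O(L^C\Lambda^{d-1-\delta})$. It remains to let $\delta$ increase to $\delta(d,s)$ along a sequence.
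\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth} assuming Propositions \ref{prop:long} and \ref{prop:short}]
We may assume that $\gamma$ is non-increasing and that $\gamma(\lambda)\ge(\log\lambda)^{-1/2}$ for $\lambda\ge2$. Put
$$\ell(n):=\lceil4n\gamma(2^n)\rceil,\qquad n_\ell:=\min\{n\ge1:\ \ell(n)\ge\ell\},\qquad\alpha_\ell:=2^{-n_\ell/4}.$$
Since $\ell(n)\to\infty$ and $\ell(n)=o(n)$, we have $n_\ell/\ell\to\infty$. Thus $\alpha_\ell$ decays as claimed and $w_\omega$ is smooth. For $\Lambda=2^n$ take $\ell=\ell(n)$ and $T=\Lambda^{-1/2}$. Then $T\le r$ for large $n$, and $\Lambda Ta_\ell\ge\kappa\Lambda^{1/4}$. The error in Proposition \ref{prop:long} is at most $L^C\Lambda^{d-1-2\gamma(\Lambda)}\le\Lambda^{d-1-\gamma(\Lambda)}$. By Proposition \ref{prop:short} with $s=4$, $N^T_{\Omega_\omega}$ equals the two terms of \eqref{eq:weyl} up to $O(L^C\Lambda^{d-2})$. We conclude as before.
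\end{proof}

\section{Long times}\label{sec:long}

In this section we prove Proposition \ref{prop:long}. Write $a:=a_\ell$ and $\psi_j:=\psi(2^\ell\cdot-j)$. We may assume that $a\le r$, and the hypotheses then give $r\ge T\ge\Lambda^{-1+\epsilon}$. Let $J$ be the set of $j$ for which $\supp\psi_j$ meets $\overline B$, so that $|J|\le C\Lambda^d$. We condition on all random variables except
$$z:=(\omega_{\ell,j})_{j\in J}.$$
All estimates will be uniform in the conditioned variables, and $\E$ denotes the expectation in $z$. For $z\in[-2,2]^J$ we write $\Phi_z$, $\Omega_z$ and $H_z$ for the map, the domain and its Laplacian. Since the $\psi_j$ sum to one, we have with $\mathbf 1=(1,\dots,1)$ the exact relation
\begin{equation}\label{eq:dilation}
\Omega_{z+\sigma\mathbf 1}=e^{a\sigma}\Omega_z.
\end{equation}

\subsection{The degree of the wave trace}

We say that a function $F$ of $z$, with values in a vector space, has \emph{degree at most $K$} if it is a finite sum of functions each of which depends on at most $K$ coordinates. For $S\subset J$, let $z_S$ be obtained from $z$ by setting the coordinates outside $S$ equal to zero. Then $F$ has degree at most $K$ if and only if
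\begin{equation}\label{eq:degree}
F(z)=\sum_{|S|\le K}\ \sum_{S'\subset S}(-1)^{|S\setminus S'|}F(z_{S'})\qquad\text{for all }z.
\end{equation}
Indeed, the sum over all $S$ always equals $F(z)$, and the inner sum vanishes for any function which is independent of some coordinate in $S$.

\begin{lemma}\label{lem:degree}
Let $f$ be an even Schwartz function with $\supp\widehat f\subset[-t_1,t_1]$. Then $z\mapsto\Tr f(\sqrt{H_z})$ has degree at most $C(1+t_1/r)$.
\end{lemma}

\begin{proof}
We pull back by $\Phi_z$. The Dirichlet form and the squared $L^2$ norm become $\int_{\Omega_0}G_z\nabla v\cdot\nabla\overline v$ and $\int_{\Omega_0}\rho_z|v|^2$, where
$$\rho_z=\det D\Phi_z,\qquad G_z=\rho_z\,(D\Phi_z^{\mathsf T}D\Phi_z)^{-1},$$
and the form domain becomes $V(\Omega_0)$. The coefficients are uniformly bounded above and below. Their values at $x$ depend only on those $z_j$ for which $x\in\supp\psi_j$. Let $\mathcal U_z(t)$ be the group on $V(\Omega_0)\times L^2(\Omega_0)$ which solves $\rho_z\partial_t^2v=\nabla\cdot G_z\nabla v$. Its speed of propagation is bounded uniformly in $z$.

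For $|t|\le r$ we write $\mathcal U_z(t)=\sum_i\mathcal U_z(t)\psi_i$. A solution with data in $\supp\psi_i$ stays within distance $Cr$ of this set. It therefore also solves the equation with parameter $z'$, provided $z'_j=z_j$ for $|j-i|\le C'$. By uniqueness, $\mathcal U_z(t)\psi_i$ depends on a bounded number of coordinates. So $\mathcal U_z(t)$ has bounded degree for $|t|\le r$.

The degree of a product is at most the sum of the degrees. By the group law, $\mathcal U_z(t)$ has degree at most $K:=C(1+t_1/r)$ for $|t|\le t_1$. Hence the pull-back of $\cos(t\sqrt{H_z})$ satisfies \eqref{eq:degree} on $V(\Omega_0)$, and by density on $L^2(\Omega_0)$. We integrate this linear identity against $(2\pi)^{-1}\widehat f(t)$ and take the trace, which is invariant under the pull-back.
\end{proof}

The next lemma shows that the expectation of a function of low degree responds slowly to a simultaneous shift of all coordinates. The number of coordinates enters only through a logarithm.

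\begin{lemma}\label{lem:bernstein}
Let $F:[-2,2]^J\to\mathbb C$ be bounded, measurable and of degree at most $K$, where $K\ge1$. Then, for every $m\ge1$,
$$\left|\frac{d^m}{d\sigma^m}\Big|_{\sigma=0}\E F(z+\sigma\mathbf 1)\right|\le C_m\left(KL^{2m}\right)^m\sup|F|.$$
\end{lemma}

\begin{proof}
For $\xi\in\R^m$ let $p_\xi:=p+\sum_{i=1}^m\xi_ip^{(i)}$ and
$$\mathcal P(\xi):=\int F(z)\prod_{j\in J}p_\xi(z_j)\,dz.$$
Since $\int p_\xi=1$, formula \eqref{eq:degree} shows that $\mathcal P$ is a polynomial of degree at most $K$.

We have $|p^{(i)}(y)|\le C_m(1-y^2)^{-2m}p(y)$ for $i\le m$ and $|y|<1$. If all $|\xi_i|\le\theta\le1$, then $p_\xi(y)$ can be negative only where $(1-y^2)^{2m}\le C_m\theta$, and there $|p_\xi(y)|\le C_m\exp(-c\,\theta^{-1/(2m)})$. We choose $\theta=c'L^{-2m}$ with $c'>0$ small, depending on $m$. Then $\int|p_\xi|\le1+1/|J|$, and so $|\mathcal P|\le e\sup|F|$ on $[-\theta,\theta]^m$. Bernstein's inequality at the center of an interval, applied in each variable, yields
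$$|\partial^\alpha\mathcal P(0)|\le C_m(K/\theta)^{|\alpha|}\sup|F|,\qquad|\alpha|\le m.$$

Finally, put $\xi_i(\sigma):=(-\sigma)^i/i!$. By Taylor's formula for $p$,
$$\E F(z+\sigma\mathbf 1)=\int F(z)\prod_{j\in J}p(z_j-\sigma)\,dz=\mathcal P(\xi(\sigma))+O(|\sigma|^{m+1})\qquad\text{as }\sigma\to0.$$
The two smooth functions of $\sigma$ thus have the same $m$-th derivative at zero, and the chain rule gives the claim.
\end{proof}

\subsection{The expectation of the oscillating part}

We set
$$\Delta_t(\lambda,z):=N^{2t}_{\Omega_z}(\lambda)-N^t_{\Omega_z}(\lambda).$$

\begin{lemma}\label{lem:mean}
The expectation $\E\Delta_t(\lambda,z)$ is negligible, uniformly for $t\ge T$ and $\Lambda/2\le\lambda\le4\Lambda$.
\end{lemma}

\begin{proof}
Let $\mathcal S_0$ be the space of Schwartz functions $g(y)$ whose Fourier transform is supported in $[-2,-\frac12]\cup[\frac12,2]$. For $g\in\mathcal S_0$ put
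\begin{equation}\label{eq:sharp}
g^\#(\tau):=g(t(\tau-\lambda))+g(t(-\tau-\lambda)).
\end{equation}
This function is even and its Fourier transform is supported in $[-2t,2t]$. Let $\mu:=\lambda t$, so that $\mu\ge\Lambda^\epsilon/2$. By (a), $|\Tr g^\#(\sqrt{H_z})|$ is at most $C\Lambda^d$ times a fixed Schwartz seminorm of $g$. A direct computation gives
$$\tau\partial_\tau g^\#=(\mathcal Lg)^\#,\qquad\mathcal L:=(\mu+y)\partial_y.$$
Moreover, $\Delta_t(\lambda,z)=\Tr g_0^\#(\sqrt{H_z})$, where $g_0(y):=-\int_y^{2y}\chi$ belongs to $\mathcal S_0$.

Multiplication by $y$ is continuous on $\mathcal S_0$, and $\partial_y$ has a continuous inverse there. For $m\ge1$ define
$$\mathcal R:=\partial_y^{-1}\sum_{i=0}^{m-1}\frac{(-y)^i}{\mu^{i+1}},\qquad\text{so that}\qquad\mathcal L\mathcal R=1-(-y/\mu)^m.$$
Let $g:=\mathcal R^mg_0$. In every Schwartz seminorm we have $g=O(\mu^{-m})$ and
$$\mathcal L^mg-g_0=\sum_{i=0}^{m-1}\mathcal L^i(\mathcal L\mathcal R-1)\mathcal R^ig_0=O(\mu^{-m}).$$

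Consider $F(z):=\Tr g^\#(\sqrt{H_z})$. It is bounded by $C_m\Lambda^d\mu^{-m}$, and by Lemma \ref{lem:degree} it has degree at most $K=C(1+t/r)$. By \eqref{eq:dilation}, $F(z+\sigma\mathbf 1)=\Tr g^\#(e^{-a\sigma}\sqrt{H_z})$, and hence
$$\frac{d^m}{d\sigma^m}\Big|_{\sigma=0}\E F(z+\sigma\mathbf 1)=(-a)^m\,\E\Tr(\mathcal L^mg)^\#(\sqrt{H_z}).$$
Lemma \ref{lem:bernstein} now gives
$$|\E\Delta_t(\lambda,z)|\le C_m\Lambda^d\left(\Big(\frac{KL^{2m}}{a\mu}\Big)^m+\mu^{-m}\right).$$
Since $t\ge T$ and $r\ge T$,
$$\frac K{a\mu}\le\frac C{a\lambda}\Big(\frac1t+\frac1r\Big)\le\frac{C'}{a\Lambda T}\le C'\Lambda^{-\epsilon}.$$
As $m$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:long}}

We use McDiarmid's inequality \cite{McD}: if a real function $F$ of independent random variables changes by at most $e_j$ when only the $j$-th variable is changed, then
$$\mathbb P\Big(|F-\E F|>y\big(\textstyle\sum_je_j^2\big)^{1/2}\Big)\le2e^{-2y^2},\qquad y>0.$$

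Let one coordinate $z_j$ vary. A point can enter or leave $\Omega_z$ only by crossing the moving part of the boundary, which is $\Phi_z(\partial\Omega_0\cap\supp\psi_j)$. So the domain does not change at all unless $\supp\psi_j$ meets $\partial\Omega_0$, and by (b) this happens for $O(r^{1-d})$ indices. For these indices the change is confined to a compact subset of a cube of side $Cr$, because $a\le r$.

Let $T\le t\le2\Lambda^{3d}$ and $\Lambda/2\le\lambda\le4\Lambda$. We apply Theorem \ref{thm:local} at the times $t$ and $2t$. The volume terms cancel, so $\Delta_t(\lambda,z)$ changes by at most $L^C(\Lambda r)^{d-1}$. McDiarmid's inequality with $y=L$ and Lemma \ref{lem:mean} show that
\begin{equation}\label{eq:conc}
|\Delta_t(\lambda,z)|\le L^C\Lambda^{d-1}r^{(d-1)/2}
\end{equation}
with probability at least $1-2e^{-2L^2}$.

Let $t_*$ be the number of the form $2^iT$ in $[\Lambda^{3d},2\Lambda^{3d})$. We take a union bound over $t=T,2T,4T,\dots,t_*/2$ and over $\lambda$ in a grid of spacing $\Lambda^{-4d}$. By (a), $N^t_{\Omega_z}$ has Lipschitz constant $O(t\Lambda^d)$ on $[\Lambda/2,4\Lambda]$. So, with probability at least $1-e^{-L^2}$, the bound \eqref{eq:conc} holds for all these $t$ and all $\lambda$ in this interval. Summing over the $O(L)$ values of $t$, we get
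\begin{equation}\label{eq:telescope}
\sup_{\Lambda/2\le\lambda\le4\Lambda}\left|N^{t_*}_{\Omega_z}(\lambda)-N^T_{\Omega_z}(\lambda)\right|\le L^C\Lambda^{d-1}r^{(d-1)/2}.
\end{equation}

It remains to remove the smoothing. By monotonicity and (a),
$$\int_{\Lambda/2}^{4\Lambda}\left|N_{\Omega_z}-N^{t_*}_{\Omega_z}\right|d\lambda\le C\int|\chi_{t_*}(\sigma)|\,|\sigma|\,(\Lambda+|\sigma|)^d\,d\sigma\le C\Lambda^{-2d}.$$
Hence every $\lambda\in[\Lambda,2\Lambda]$ lies between two points $\lambda_\pm$, at distance at most $\Lambda^{-d}$ from it, where $|N_{\Omega_z}-N^{t_*}_{\Omega_z}|\le1$. Since $T\le1$, we have $N^T_{\Omega_z}(\lambda_\pm)=N^T_{\Omega_z}(\lambda)+O(1)$. The proposition follows from \eqref{eq:telescope} at $\lambda_\pm$ and the monotonicity of $N_{\Omega_z}$. \qed

\section{Short times}\label{sec:short}

We now prove Proposition \ref{prop:short}. Constants in this section may depend on $\Omega$.

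\subsection{Smoothing the boundary}

Using the flow of a smooth vector field transversal to $\partial\Omega$, we identify a neighborhood of $\partial\Omega$ smoothly with $\Sigma\times(-1,1)$, where $\Sigma$ is a smooth closed hypersurface. We can do this so that $\Omega$ is given there by $\{(q,y):\ y<u(q)\}$ with $u\in C^s(\Sigma)$ and $|u|<1/2$. Convolution in charts with a kernel of width $T$ and sufficiently many vanishing moments gives $u_T\in C^\infty(\Sigma)$ such that, for integers $i\ge0$,
\begin{equation}\label{eq:moll}
\|u_T-u\|_{C^i}\le CT^{s-i}\quad(i<s),\qquad\|u_T\|_{C^i}\le C_iT^{s-i}\quad(i\ge s).
\end{equation}
Let $\Omega_T$ be the smooth domain obtained by replacing $u$ with $u_T$.

\begin{lemma}\label{lem:smoothing}
Under the assumptions of Proposition \ref{prop:short}, $N^T_\Omega(\lambda)-N^T_{\Omega_T}(\lambda)=O(L^C\Lambda^dT^s)$.
\end{lemma}

\begin{proof}
Let $\zeta\in C_0^\infty(-1,1)$ with $\zeta(0)=1$. The map
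$$\Psi(q,y):=\Big(q,\ y+(u_T-u)(q)\,\zeta\big((y-u(q))/T\big)\Big)$$
extends by the identity to $\R^d$ and takes $\Omega$ to $\Omega_T$. It differs from the identity only within distance $CT$ of $\partial\Omega$, and $|D\Psi-I|\le CT^{s-1}$. In Euclidean coordinates let $\Psi_\theta:=\mathrm{id}+\theta(\Psi-\mathrm{id})$ for $0\le\theta\le1$. The domains $\Omega^\theta:=\Psi_\theta(\Omega)$ are admissible with respect to the base domain $\Omega$, so (a) and \eqref{eq:courant} hold uniformly in $\theta$. Let $\varphi_j$ be orthonormal eigenfunctions of $\Omega^\theta$, and let $Y$ be the set of points of $\Omega^\theta$ within distance $C_1T$ of the boundary, where $C_1$ is a large constant.

We first claim that, for $\Lambda/2\le\sigma\le4\Lambda$,
\begin{equation}\label{eq:layer}
\sum_{|\lambda_j-\sigma|\le1/T}\int_Y|\varphi_j|^2\le L^C\Lambda^{d-1}.
\end{equation}
Choose a Schwartz function $g\ge0$ with $g\ge1$ on $[-1,1]$ and $\supp\widehat g\subset(-1,1)$. Define $g^\#$ by \eqref{eq:sharp} with $(T,\sigma)$ in place of $(t,\lambda)$. By finite speed of propagation, the kernel of $g^\#(\sqrt{H_{\Omega^\theta}})$ on the diagonal outside $Y$ has its Euclidean value
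$$k_0:=d\,c_d\int_0^\infty g^\#(\tau)\tau^{d-1}\,d\tau=O(\Lambda^{d-1}/T).$$
By \eqref{eq:courant} and an integration by parts, the trace of this operator is $|\Omega^\theta|k_0+O(L^C\Lambda^{d-1})$. The integral of the diagonal over $Y$ is therefore $|Y|k_0+O(L^C\Lambda^{d-1})$. Since $|Y|\le CT$, this proves \eqref{eq:layer}.

Now pull back by $\Psi_\theta$, as in the proof of Lemma \ref{lem:degree}. The coefficients $G_\theta$ and $\rho_\theta$ are analytic in $\theta$. Their $\theta$-derivatives are $O(T^{s-1})$ and are supported within distance $CT$ of the boundary. By analytic perturbation theory \cite[Ch.~VII]{Kato}, each $\lambda_j^2$ is Lipschitz in $\theta$, and for almost every $\theta$
$$\partial_\theta\lambda_j^2=\int_\Omega\left((\partial_\theta G_\theta)\nabla v_j\cdot\nabla\overline{v_j}-\lambda_j^2(\partial_\theta\rho_\theta)|v_j|^2\right),\qquad v_j:=\varphi_j\circ\Psi_\theta.$$
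In particular $|\partial_\theta\lambda_j|\le C\lambda_j$ for all $j$. If $\Lambda/2\le\lambda_j\le4\Lambda$, we estimate the gradient term by \eqref{eq:ims} with a cut-off at scale $T\ge1/\Lambda$, and obtain
$$|\partial_\theta\lambda_j|\le CT^{s-1}\Lambda\int_Y|\varphi_j|^2.$$

The difference to be estimated is at most $\int_0^1\sum_j|f'_{\lambda,T}(\lambda_j)|\,|\partial_\theta\lambda_j|\,d\theta$. For $\tau\ge0$ and every $M$ we have $|f'_{\lambda,T}(\tau)|\le C_MT(1+T|\tau-\lambda|)^{-M}$. The eigenvalues outside $[\Lambda/2,4\Lambda]$ thus make a negligible contribution. We group the others into intervals of length $1/T$ and use \eqref{eq:layer}. This gives the bound $CT\cdot T^{s-1}\Lambda\cdot L^C\Lambda^{d-1}$, as claimed.
\end{proof}

\subsection{Proof of Proposition \ref{prop:short}}

For the smoothed domain we use the following uniform version of Ivrii's expansion, which is derived in Appendix \ref{app}. We write $x=(x',x_d)$.

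\begin{lemma}\label{lem:uniform}
For every integer $M\ge d$ there are $k$ and $C$ with the following property. Let $D$ be a bounded smooth domain which coincides in $\{|x|<5\}$ with $\{x_d<\phi(x')\}$, where $\phi\in C_0^\infty(\{|x'|<6\})$ and $\|\phi\|_{C^k}\le1/C$. Then, for all $\beta\in C_0^\infty(\{|x|<3\})$ and $\mu\ge1$,
$$\Big|\Tr\beta f_{\mu,1}(\sqrt{H_D})-\sum_{n<M}A_n(D,\beta)\mu^{d-n}\Big|\le C\|\beta\|_{C^k}\,\mu^{d-M}.$$
\end{lemma}

Let $D:=T^{-1}\Omega_T$ and $\mu:=\lambda T\ge\Lambda^\epsilon$, so that $N^T_{\Omega_T}(\lambda)=\Tr f_{\mu,1}(\sqrt{H_D})$. In any ball of radius $10$ centered on $\partial D$, the boundary is a graph over its tangent plane. By \eqref{eq:moll}, each $C^k$ norm of this graph is $O(T^{\min\{s,2\}-1})$, which tends to zero.

Choose $O(T^{1-d})$ functions $\beta_i$, with uniformly bounded derivatives and supported in balls of radius $3$ centered on $\partial D$, whose sum is one within distance $1$ of $\partial D$. After a rigid motion, Lemma \ref{lem:uniform} applies to each $\beta_i$. On the support of $1-\sum_i\beta_i$, the diagonal of the kernel of $f_{\mu,1}(\sqrt{H_D})$ has its Euclidean value, which is $c_d\mu^d+O(\mu^{d-M})$. Summing and scaling back, we find
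\begin{equation}\label{eq:smoothexp}
N^T_{\Omega_T}(\lambda)=\sum_{n<M}A_n(\Omega_T)\lambda^{d-n}+O(\Lambda^d\mu^{-M}).
\end{equation}
We fix $M>s$ so large that $\mu^{-M}\le T^s$.

For $n\ge1$, the integrand of $A_n(\Omega_T)$ is, in local coordinates on $\Sigma$, a sum of terms
$$b(q,u_T,\nabla u_T)\prod_i\partial^{\alpha_i}u_T,\qquad|\alpha_i|\ge2,\qquad\sum_i(|\alpha_i|-1)\le n-1,$$
with smooth $b$. If $n<s$, then \eqref{eq:moll} gives $A_n(\Omega_T)=A_n(\Omega)+O(T^{s-n})$, and this also holds for $n=0$. If $n\ge s$, then $\sum_i(|\alpha_i|-s)_+\le n-s$, and \eqref{eq:moll} gives $A_n(\Omega_T)=O(T^{s-n})$. In both cases the resulting error in \eqref{eq:smoothexp} is $O(\Lambda^{d-n}T^{s-n})=O(\Lambda^dT^s)$. Together with Lemma \ref{lem:smoothing}, this proves Proposition \ref{prop:short}. \qed

\appendix

\section{Uniformity in Ivrii's expansion}\label{app}

We use Ivrii's description of the singularity of the wave trace at time zero \cite{Ivrii80,IvriiBook}; for the Dirichlet condition see also \cite[Secs.~17.5 and 29.3]{Hormander}. It requires no assumption on the billiard flow and reads as follows.

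\emph{For every bounded smooth domain $D$ and either boundary condition, there is a $t_0\in(0,1]$ such that, for every $\beta\in C^\infty(\overline D)$ and every $M$,}
\begin{equation}\label{eq:ivrii}
\Tr\beta f_{\mu,t_0}(\sqrt{H_D})=\sum_{n<M}A_n(D,\beta)\mu^{d-n}+O(\mu^{d-M}),\qquad\mu\ge1.
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:uniform}]
First fix $D$, and put $S_t(\mu):=\Tr\beta f_{\mu,t}(\sqrt{H_D})$ for $\mu\in\R$. By the uniform boundedness principle, the implicit constant in \eqref{eq:ivrii} is at most $C\|\beta\|_{C^{k_1}}$ for some $C$ and $k_1$ depending on $D$ and $M$. Given $\mu\ge2$, let $q$ be the Taylor polynomial of degree $M-1$ at $\mu$ of the function $\sigma\mapsto\sum_{n<M}A_n(D,\beta)\sigma^{d-n}$. Then
$$|S_{t_0}(\sigma)-q(\sigma)|\le C\|\beta\|_{C^{k_1}}\,\mu^{d-M}(1+|\sigma-\mu|)^M,\qquad\sigma\in\R.$$
For $|\sigma-\mu|\le\mu/2$ this follows from \eqref{eq:ivrii}. Otherwise it follows from $|S_{t_0}(\sigma)|\le C\|\beta\|_{C^0}(1+|\sigma|)^d$ and $M\ge d$. For $t\le t_0/2$ we have $S_t=S_{t_0}*\chi_t$ and $q=q*\chi_t$, and therefore
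\begin{equation}\label{eq:allt}
\Big|S_t(\mu)-\sum_{n<M}A_n(D,\beta)\mu^{d-n}\Big|\le C\|\beta\|_{C^{k_1}}\,\mu^{d-M}t^{-M}.
\end{equation}

Suppose now that the lemma fails. Its left side depends only on $\phi$, $\beta$ and $\mu$, by finite speed of propagation and the locality of the coefficients. For every $k$ there are then $\phi_k$, $\beta_k$ and $\mu_k\ge1$ with $\|\phi_k\|_{C^k}\le2^{-k^2}$ and $\|\beta_k\|_{C^k}=1$ for which the left side exceeds $2^{k^2}\mu_k^{d-M}$.

With $e_1$ the first coordinate vector, the function
$$\phi_*(x'):=\sum_{k\ge1}2^{-k}\phi_k(2^kx'-20e_1)$$
is smooth and compactly supported, and its terms have disjoint supports. Choose a bounded smooth domain $D_*$ which coincides with $\{x_d<\phi_*(x')\}$ in $\{|x|<20\}$. For large $k$ we apply \eqref{eq:allt} to $D_*$ with
$$t=2^{-k},\qquad\mu=2^k\mu_k,\qquad\beta(x)=\beta_k(2^kx-20e_1).$$
By scaling and locality, the left side of \eqref{eq:allt} equals that of the lemma for $\phi_k$, $\beta_k$ and $\mu_k$. The right side is at most $C2^{k(k_1+d)}\mu_k^{d-M}$, with $C$ and $k_1$ independent of $k$. This is a contradiction for large $k$.
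\end{proof}

\end{document}
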